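\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{def*}{Definition}
\newtheorem*{ex*}{Example}
\newtheorem*{rmk*}{Remark}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\begin{document}

\title{Integrable elliptic Hubbard chains from freezing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hubbard chain with elliptic hopping, which interpolates between the nearest-neighbour and $1/r$ Hubbard chains. G\"ohmann and Inozemtsev conjectured in 1995 that such a model is integrable. We prove this by constructing an explicit commuting transfer matrix, for any length and coupling. It comes from freezing a hybrid system, in which two Hubbard chains live on sites that move classically, at an equilibrium of the sites. Its logarithm generates commuting hamiltonians, of which the $m$th couples at most $m+1$ sites at a time.

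We then derive exact finite-size Bethe equations for any number of electrons. They are an elliptic version of the Lieb--Wu equations. For generic spin-dependent twists and all but finitely many couplings, their solutions are in bijection with the eigenstates. We also obtain commuting families for periodic and antiperiodic boundary conditions, and for the infinite chain with $1/\sinh$ hopping.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mathematical version}

A Hubbard chain describes fermions of two spins that hop between sites and interact when they share a site. For nearest-neighbour hopping it is a classic integrable model, with Bethe equations due to Lieb and Wu \cite{LW} and a commuting transfer matrix due to Shastry \cite{Sha}. Here we study the chain whose hopping matrix is Krichever's Lax matrix \cite{Kri} at equispaced positions.

Fix $L\geqslant 2$ and a lattice $\Lambda=\Z+\tau\Z$ with $\mathrm{Im}\,\tau>0$. Let $\theta$ be the odd theta function of $\Lambda$ with $\theta'(0)=1$, and put
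\[
\rho(x)=\frac{\theta'(x)}{\theta(x)},\qquad
\phi(x,\lambda)=\frac{\theta(x+\lambda)}{\theta(x)\,\theta(\lambda)} .
\]
Define $L\times L$ matrices $C$ and $h$ by
\begin{equation}\label{eq:C}
C(w,\lambda)_{kj}=\phi\Bigl(\frac{k-j}{L}+w,\lambda\Bigr)=\frac{\delta_{kj}}{w}+h(\lambda)_{kj}+O(w).
\end{equation}
Thus $h(\lambda)_{kj}=\phi((k-j)/L,\lambda)$ for $k\neq j$, and $h(\lambda)_{jj}=\rho(\lambda)$. Given a coupling $U\in\C$ and \emph{twists} $\lambda_\up,\lambda_\dn\in\C\setminus\Lambda$, the \emph{elliptic Hubbard chain} has hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{\sigma=\up,\dn}\,\sum_{j,k=1}^L h(\lambda_\sigma)_{kj}\,c^\dagger_{k\sigma}c_{j\sigma}+U\sum_{j=1}^L n_{j\up}n_{j\dn}.
\end{equation}
Here the $c_{j\sigma}$ are canonical fermions and $n_{j\sigma}=c^\dagger_{j\sigma}c_{j\sigma}$. We write $N_\sigma=\sum_j n_{j\sigma}$ and $N=N_\up+N_\dn$, both for the operators and for their eigenvalues. The \emph{total twist} is $\nu=\lambda_\up+\lambda_\dn$.

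G\"ohmann and Inozemtsev \cite{GI} found Yangian symmetries for the Hubbard chains with $1/\sin$ and $1/\sinh$ hopping. They conjectured that these chains are integrable, and that they are special cases of an integrable chain with elliptic hopping. The closest result that we know is due to Inozemtsev and Sasaki \cite{IS}. For the elliptic chain, which up to a gauge transformation is \eqref{eq:H} with $\lambda_\up=\lambda_\dn$, they found the first conserved currents and the two-electron wave functions. Higher currents and the many-electron problem were left open, see \cite[\S6]{Ino02}. The goal of this paper is to supply the commuting hierarchy and the equations for the spectrum.

Our tool is \emph{freezing}. It goes back to Polychronakos \cite{Pol}, and was used by Chalykh \cite{Cha} to prove the integrability of the Inozemtsev spin chain. We follow the form given to it by Klabbers and Lamers \cite{KL}, who build on \cite{MV,LRS}. One starts from a `hybrid' system of quantum operators on a classical background. These obey a zero-curvature equation, which equates a commutator with derivatives along the classical motion. If all classical particles move with a common constant velocity, and the operators depend only on differences of positions, then the derivatives vanish and the operators commute. In \cite{KL} this is applied to spin-Ruijsenaars systems. For the Hubbard chain the hybrid system has to be found first.

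\subsection{Theoretical-physical version}

Gebhard and Ruckenstein \cite{GR} introduced the $1/r$ Hubbard chain as an itinerant parent of the Haldane--Shastry spin chain. The hopping $1/\sinh\kappa r$, studied by Bares and Gebhard \cite{BG} with the asymptotic Bethe ansatz, connects it to the nearest-neighbour chain. Wrapping this hopping around a ring threaded by a flux gives \eqref{eq:H}. At half filling and strong coupling, the exchange is governed by $\phi(x,\lambda)\,\phi(-x,\lambda)=\wp(\lambda)-\wp(x)$, so one obtains the Inozemtsev spin chain \cite{Ino90}. The elliptic Hubbard chain therefore has all these models as limits, along with the Heisenberg chain. It should not be confused with the variable-range model that Murakami \cite{Mur} built from the nearest-neighbour Lax operator.

Our transfer matrix describes one simultaneous jump of all electrons. Each electron jumps freely, with amplitude $C(w,\lambda_\sigma)$. In addition, the two electrons on a doubly occupied site may jump together to a common site, with amplitude $U\,C(w,\nu)$. There are no other processes. In the hybrid system, the sites before and after the jump are two species of classical particles, and $U$ acts on them as a constant force.

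\subsection{Overview of our results}

In normal-ordered form, the transfer matrix is
\begin{equation}\label{eq:Qnormal}
Q(w)={:}\exp\biggl(\,\sum_{\sigma,j,k}\bigl(C(w,\lambda_\sigma)-1\bigr)_{kj}\,c^\dagger_{k\sigma}c_{j\sigma}+U\sum_{j,k}C(w,\nu)_{kj}\,\eta^+_k\eta^-_j\biggr){:}\ ,
\end{equation}
where $\eta_k^+=c^\dagger_{k\up}c^\dagger_{k\dn}$ and $\eta_j^-=c_{j\dn}c_{j\up}$. Our main result settles the conjecture of \cite{GI}.

\begin{thm*}[Theorem~\ref{thm:main} and Proposition~\ref{prp:charges}]
Let $\nu\notin\Lambda$. The operators $Q(w)$ commute with each other. Writing $\log\bigl(w^NQ(w)\bigr)=\sum_{m\geqslant1}I_m w^m$, one has $I_1=H$, and each term of $I_m$ acts on at most $m+1$ sites.
\end{thm*}

Periodic and antiperiodic boundary conditions have $\nu\in\Lambda$, where \eqref{eq:Qnormal} has a pole. Theorem~\ref{thm:zero} gives the commuting family in that case. The $1/\sin$ and $1/\sinh$ chains are treated in \S\ref{sec:examples}.

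Our second result concerns the spectrum. Throughout, a hat means that $\tau$ is replaced by $L\tau$, as in $\hat\Lambda=\Z+L\tau\Z$ and $\hat\theta,\hat\rho,\hat\phi$. For $U\neq0$ set
\begin{equation}\label{eq:u}
u(z)=L\,\hat\rho(z)+\frac{L^2}{U}\,\hat\rho'(z).
\end{equation}

\begin{thm*}[Theorems~\ref{thm:bethe} and \ref{thm:complete}]
Let $\lambda_\up\pm\lambda_\dn\notin\Lambda$. Each joint eigenstate has Bethe roots $z_1,\dots,z_N$ and monic polynomials $A_\up,A_\dn$, of degrees $N_\dn,N_\up$ respectively, such that
\[
A_\sigma\bigl(u(z_a)+\partial_\lambda\bigr)\,\theta(\lambda-z_a)\big|_{\lambda=\lambda_\sigma}=0,\qquad 1\leqslant a\leqslant N,\quad \sigma=\up,\dn.
\]
Moreover $\sum_a z_a\equiv N_\up\lambda_\up+N_\dn\lambda_\dn+n\tau \bmod\Z$ for an integer $n$, and the energy is $2\pi\I n+L\sum_a\hat\rho(z_a)$. For generic twists and all but finitely many $U$, each solution belongs to exactly one eigenstate.
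\end{thm*}

The genericity condition is explicit. For equal twists we derive the limiting equations (Corollary~\ref{cor:equal}), but there we do not prove that every solution is physical.

\subsection{Outline}

In \S\ref{sec:classical} we define the classical system and exhibit its equilibria. In \S\ref{sec:hybrid} we couple it to fermions and prove the zero-curvature equation. In \S\ref{sec:freezing} we freeze, and describe the resulting hamiltonians and their limits. The Bethe equations are derived in \S\ref{sec:spectrum}, and \S\ref{sec:discussion} lists what remains open. The elliptic identities that we use are collected in \S\ref{app}.

\section{Classical case}\label{sec:classical}

\subsection{A two-species many-body system}

Consider particles at positions $x_1,\dots,x_L$ and $y_1,\dots,y_L$, all distinct modulo $\Lambda$, with nonzero velocities. Put
\begin{equation}\label{eq:p}
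\begin{aligned}
p_k&=\sum_{l}\dot y_l\,\rho(x_k-y_l)-\sum_{m\neq k}\dot x_m\,\rho(x_k-x_m),\\
\tilde p_j&=\sum_{l\neq j}\dot y_l\,\rho(y_j-y_l)-\sum_{m}\dot x_m\,\rho(y_j-x_m).
\end{aligned}
\end{equation}

\begin{def*}
A \emph{classical trajectory} is a solution of
\begin{equation}\label{eq:eom}
\ddot x_k=\dot x_k\,(\mu-2p_k)-U,\qquad
\ddot y_j=-\dot y_j\,(\mu-2\tilde p_j)+U,\qquad
\sum_k\dot x_k=\sum_j\dot y_j,
\end{equation}
for some function $\mu(t)$.
\end{def*}

The function $\mu$ is a multiplier for the last constraint. Velocity-dependent forces of this type are familiar from the Ruijsenaars--Schneider system and its field analogue \cite{ZZ}. We will not need a Poisson structure.

\subsection{Classical equilibrium configurations}

As in \cite{KL}, an equilibrium is a trajectory on which all particles have the same constant velocity.

\begin{lem}\label{lem:equil}
Let $\Lambda'\supset\Lambda$ be a lattice of index $L$, let $x_1^\star,\dots,x_L^\star$ represent $\Lambda'/\Lambda$, and let $w\notin\Lambda'$. Then $x_j=x_j^\star+t$, $y_j=x_j^\star-w+t$ is a classical trajectory. On it, all $p_k$ and $\tilde p_j$ equal the same constant $p$.
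\end{lem}

\begin{proof}
The function $f(x)=\sum_j\bigl(\rho(x-x_j^\star+w)-\rho(x-x_j^\star)\bigr)$ is elliptic for $\Lambda'$. Its only poles modulo $\Lambda'$ are simple ones at $0$ and $-w$, so $f(x)=f(-w-x)$. The numbers $p_k$ and $\tilde p_j$ are the constant Laurent coefficients of $f$ at $x_k^\star$ and $x_j^\star-w$. Hence they all coincide, and \eqref{eq:eom} holds with $\mu=2p+U$.
\end{proof}

When $\Lambda'/\Lambda$ is cyclic, the $x_j^\star$ are the positions in the modular family of equilibria of \cite{KL}. We will take $x_j^\star=j/L$, so that $\Lambda'=L^{-1}\hat\Lambda$.

\section{Hybrid Hubbard system}\label{sec:hybrid}

\subsection{The intertwiner}

We identify the Fock space $\F$ with the Grassmann algebra on generators $\xi_{j\sigma}$. Then $c^\dagger_{j\sigma}$ is left multiplication by $\xi_{j\sigma}$, and $c_{j\sigma}$ is the left derivative. Elements of $\F$ are also read as multiplication operators. Put $d_j=\xi_{j\up}\xi_{j\dn}$.

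\begin{def*}
Let $\nu\notin\Lambda$. Along a classical trajectory set
\begin{equation}\label{eq:psi}
\psi_{j\sigma}=\sum_k\phi(x_k-y_j,\lambda_\sigma)\,\xi_{k\sigma},\qquad
b_j=\sum_k\frac{U}{\dot x_k\,\dot y_j}\,\phi(x_k-y_j,\nu)\,d_k .
\end{equation}
The \emph{intertwiner} is the linear map $Q\colon\F\to\F$ with
\begin{equation}\label{eq:Q}
Q(1)=1,\qquad Q(\xi_{j\sigma})=\psi_{j\sigma},\qquad Q(d_j)=\psi_{j\up}\psi_{j\dn}+b_j,
\end{equation}
and $Q(m_1\cdots m_L)=Q(m_1)\cdots Q(m_L)$ for $m_j\in\{1,\xi_{j\up},\xi_{j\dn},d_j\}$.
\end{def*}

The map $Q$ preserves $N_\up$ and $N_\dn$. In particular it preserves parity, so the product rule holds for any ordering of the sites. At $U=0$ it is the second quantisation of an elliptic Cauchy matrix. Such matrices implement B\"acklund transformations of Calogero--Moser systems, cf.\ \cite{NP}. The link between B\"acklund transformations and Baxter's $Q$-operators goes back to \cite{PG}.

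\begin{lem}\label{lem:rules}
For any even derivation $\delta$ of $\F$ one has
\begin{equation}\label{eq:der}
\delta\,Q=\sum_{j,\sigma}(\delta\psi_{j\sigma})\,Q\,c_{j\sigma}+\sum_j(\delta b_j)\,Q\,\eta_j^- ,
\end{equation}
and the same formula gives the time derivative $\dot Q$. Moreover,
\begin{equation}\label{eq:create}
\begin{gathered}
Q\,c^\dagger_{j\up}=\psi_{j\up}\,Q+b_j\,Q\,c_{j\dn},\qquad
Q\,c^\dagger_{j\dn}=\psi_{j\dn}\,Q-b_j\,Q\,c_{j\up},\\
Q\,n_{j\up}n_{j\dn}=(\psi_{j\up}\psi_{j\dn}+b_j)\,Q\,\eta_j^- .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Apply both sides to $m_1\cdots m_L$. For \eqref{eq:der}, use the Leibniz rule and compare the terms belonging to site $j$. In each case we may move $m_j$ to the front, so it suffices to check the four values of $m_j$. These checks are immediate from \eqref{eq:Q}, $\psi_{j\sigma}^2=0$, $c_{j\up}d_j=\xi_{j\dn}$ and $c_{j\dn}d_j=-\xi_{j\up}$.
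\end{proof}

\subsection{Hybrid dynamics}

Attach an inhomogeneous Hubbard hamiltonian to each species:
\[
H_x=\sum_{\sigma,m,k}h^\sigma_{mk}\,c^\dagger_{m\sigma}c_{k\sigma}+\sum_k\frac{U}{\dot x_k}\,n_{k\up}n_{k\dn},\qquad
H_y=\sum_{\sigma,l,j}\tilde h^\sigma_{lj}\,c^\dagger_{l\sigma}c_{j\sigma}+\sum_j\frac{U}{\dot y_j}\,n_{j\up}n_{j\dn}.
\]
For $m\neq k$ and $l\neq j$ the hopping amplitudes are
\[
\begin{aligned}
h^\sigma_{mk}&=\dot x_k\,\phi(x_m-x_k,\lambda_\sigma),&\qquad h^\sigma_{kk}&=\dot x_k\,\rho(\lambda_\sigma)+p_k,\\
\tilde h^\sigma_{lj}&=\dot y_l\,\phi(y_l-y_j,\lambda_\sigma),& \tilde h^\sigma_{jj}&=\dot y_j\,\rho(\lambda_\sigma)+\tilde p_j .
\end{aligned}
\]

\begin{thm}\label{thm:hybrid}
Along any classical trajectory,
\begin{equation}\label{eq:zc}
\dot Q=H_x\,Q-Q\,H_y .
\end{equation}
\end{thm}

For one electron, \eqref{eq:zc} is a semi-discrete zero-curvature equation of the kind found in \cite{ZZ}. What is new is that it holds on the interacting Fock space.

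\begin{proof}
\emph{Step 1: reduction to one and two electrons.}
The hopping term of $H_x$ and the operators $n_{k\sigma}$ are even derivations. Apply \eqref{eq:der} first for $n_{k\dn}$ and then for $n_{k\up}$. Since $d_k\,\xi_{k\sigma}=0$ and $n_{k\up}n_{k\dn}\psi_{l\sigma}=0$, we get
\[
n_{k\up}n_{k\dn}\,Q=\sum_{j,l}(n_{k\up}\psi_{j\up})(n_{k\dn}\psi_{l\dn})\,Q\,c_{l\dn}c_{j\up}+\sum_j(n_{k\up}n_{k\dn}b_j)\,Q\,\eta_j^- .
\]
This determines $H_xQ$. Computing $\dot Q$ from \eqref{eq:der} and $QH_y$ from \eqref{eq:create}, we find
\[
H_xQ-QH_y-\dot Q=\sum_{j,\sigma}X_{j\sigma}\,Q\,c_{j\sigma}+\sum_{j,l}Y_{jl}\,Q\,c_{l\dn}c_{j\up},
\]
where $X_{j\sigma},Y_{jl}\in\F$ are given by
\begin{align*}
X_{j\sigma}&=H_x\psi_{j\sigma}-\sum_l\tilde h^\sigma_{lj}\,\psi_{l\sigma}-\dot\psi_{j\sigma},\\
Y_{jl}&=\sum_k\frac{U}{\dot x_k}\,\phi(x_k-y_j,\lambda_\up)\,\phi(x_k-y_l,\lambda_\dn)\,d_k-\tilde h^\up_{lj}\,b_l-\tilde h^\dn_{jl}\,b_j\\
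&\qquad+\delta_{jl}\Bigl(H_xb_j-\dot b_j-\frac{U}{\dot y_j}\,(\psi_{j\up}\psi_{j\dn}+b_j)\Bigr).
\end{align*}
We show that all these vanish. Fix $j$ and write $s_k=x_k-y_j$.

\emph{Step 2: $X_{j\sigma}=0$.}
Write $\lambda=\lambda_\sigma$ and $V=\sum_k\dot x_k=\sum_l\dot y_l$. By \eqref{eq:fay3} and \eqref{eq:p},
\[
\begin{aligned}
\sum_k h^\sigma_{mk}\,\phi(x_k-y_j,\lambda)&=\Xi\,\phi(s_m,\lambda)+\dot x_m\,\phi'(s_m,\lambda),\\
\sum_l \tilde h^\sigma_{lj}\,\phi(x_m-y_l,\lambda)&=\Xi\,\phi(s_m,\lambda)+\dot y_j\,\phi'(s_m,\lambda),
\end{aligned}
\]
with the same coefficient
\[
\Xi=V\bigl(\rho(\lambda)-\rho(s_m+\lambda)\bigr)+\sum_l\dot y_l\,\rho(x_m-y_l)+\sum_k\dot x_k\,\rho(x_k-y_j).
\]
The difference of the two lines is the coefficient of $\xi_{m\sigma}$ in $\dot\psi_{j\sigma}$.

\emph{Step 3: $Y_{jl}=0$ for $l\neq j$.}
The coefficient of $d_k$ vanishes by Fay's identity \eqref{eq:fay}, with $a=x_k-y_j$ and $b=x_k-y_l$.

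\emph{Step 4: $Y_{jj}=0$.}
For $m\neq k$, the monomial $\xi_{m\up}\xi_{k\dn}$ occurs only in $H_xb_j$ and $\psi_{j\up}\psi_{j\dn}$. Its coefficient in $Y_{jj}$ is $U/\dot y_j$ times
\[
\phi(s_m-s_k,\lambda_\up)\,\phi(s_k,\nu)+\phi(s_k-s_m,\lambda_\dn)\,\phi(s_m,\nu)-\phi(s_m,\lambda_\up)\,\phi(s_k,\lambda_\dn),
\]
which vanishes by \eqref{eq:fay}. It remains to consider $d_k$. Put $\Phi=\phi(s_k,\nu)$, $\Phi'=\phi'(s_k,\nu)$ and $r=\rho(\lambda_\up)+\rho(\lambda_\dn)$. By \eqref{eq:fay2}, the coefficient of $d_k$ is $U/(\dot x_k\dot y_j)$ times
\[
\begin{aligned}
&(\dot y_j-\dot x_k)(r\,\Phi-\Phi')
+\Bigl((\dot x_k-\dot y_j)\,r+2p_k-2\tilde p_j+\frac{U}{\dot x_k}-\frac{U}{\dot y_j}\Bigr)\Phi
-(\dot x_k-\dot y_j)\,\Phi'+\Bigl(\frac{\ddot x_k}{\dot x_k}+\frac{\ddot y_j}{\dot y_j}\Bigr)\Phi\\
&\qquad=\Bigl(\frac{\ddot x_k+U}{\dot x_k}+2p_k+\frac{\ddot y_j-U}{\dot y_j}-2\tilde p_j\Bigr)\Phi .
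\end{aligned}
\]
By \eqref{eq:eom} the last bracket is $\mu-\mu=0$.
\end{proof}

\section{Freezing}\label{sec:freezing}

We now evaluate the hybrid system at an equilibrium. The displacement between the two species becomes the spectral parameter.

\begin{def*}
For $\nu\notin\Lambda$ and $w\notin L^{-1}\hat\Lambda$, the \emph{transfer matrix} $Q(w)$ is the intertwiner at the equilibrium of Lemma~\ref{lem:equil} with $x_j^\star=j/L$. That is, it is given by \eqref{eq:Q} with
\begin{equation}\label{eq:frozen}
\psi_{j\sigma}=\sum_kC(w,\lambda_\sigma)_{kj}\,\xi_{k\sigma},\qquad b_j=U\sum_kC(w,\nu)_{kj}\,d_k .
\end{equation}
\end{def*}

This agrees with \eqref{eq:Qnormal}. Indeed, the quartic term there replaces any subset of the $d_j$ by the corresponding $b_j$. By Taylor's formula, the quadratic term substitutes $\psi_{j\sigma}$ for the remaining $\xi_{j\sigma}$.

\begin{thm}\label{thm:main}
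Let $\lambda_\up,\lambda_\dn,\nu\notin\Lambda$ and $U\in\C$. Then for all $w,w'$
\[
[H,Q(w)]=0,\qquad [Q(w),Q(w')]=0 .
\]
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main}}

The intertwiner depends only on velocities and differences of positions, so $\dot Q=0$ at equilibrium. By Lemma~\ref{lem:equil}, there we also have $H_x=H_y=H+pN$. Since $Q(w)$ commutes with $N$, equation \eqref{eq:zc} becomes $[H,Q(w)]=0$.

Next we show that $H$ has simple spectrum for a dense set of parameters. By Lemma~\ref{lem:fourier}, its eigenvalues at $U=0$ are
\[
\sum_{n\in S_\up}\varepsilon_n(\lambda_\up)+\sum_{n\in S_\dn}\varepsilon_n(\lambda_\dn),\qquad S_\up,S_\dn\subseteq\Z/L\Z .
\]
The poles of $\varepsilon_n$ form the coset $-n\tau+\hat\Lambda$, and these $L$ cosets are disjoint. So the $4^L$ eigenvalues are distinct as meromorphic functions of the twists. The discriminant of $H$ is holomorphic on the connected set $(\C\setminus\Lambda)^2\times\C$ of parameters $(\lambda_\up,\lambda_\dn,U)$, and we have just seen that it is not identically zero. Hence it is nonzero on a dense open subset.

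On that subset $Q(w)$ and $Q(w')$ commute with a matrix with simple spectrum, and therefore with each other. The general case follows by continuity. \qed

\subsection{Explicit hamiltonians}

The operator $w^NQ(w)$ is obtained from \eqref{eq:Qnormal} by replacing $C(w,\lambda_\sigma)$ with $w\,C(w,\lambda_\sigma)$ and $C(w,\nu)$ with $w^2\,C(w,\nu)$. By \eqref{eq:C} the exponent then becomes $wH+O(w^2)$. We may therefore define commuting hamiltonians by
\begin{equation}\label{eq:Im}
\log\bigl(w^NQ(w)\bigr)=\sum_{m\geqslant1}I_m\,w^m,\qquad I_1=H .
\end{equation}

\begin{prp}\label{prp:charges}
The operator $I_m$ is a polynomial in $U$ of degree at most $m$, and a sum of terms that each act on at most $m+1$ sites. The operators $N,I_2,\dots,I_{L+1}$ span a space of dimension at least $L$.
\end{prp}

\begin{proof}
Write the exponent as $\sum_eX_e$, where $e$ runs over sets of one or two sites and $X_e=O(w)$ is even and supported on $e$. Replace $X_e$ by $a_eX_e$, with formal variables $a_e$. Suppose that the sets $e$ occurring in a monomial in these variables split into two nonempty families with disjoint supports. Set all other variables to zero. The normal-ordered exponential then factors into two commuting operators, one for each family, so this monomial does not occur in its logarithm. Thus only connected families contribute. A contribution to $w^m$ has at most $m$ factors $X_e$, each of degree at most one in $U$. This proves the first sentence.

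Consider one electron of spin $\sigma$, and let $m\geqslant2$. By Lemma~\ref{lem:fourier}, the eigenvalues of $I_m$ are, up to a common constant, the values of $L^m\hat\rho^{(m-1)}(z)/m!$ at the $L$ points $z=\lambda_\sigma+n\tau$. The functions $1,\hat\rho',\dots,\hat\rho^{(L)}$ span the $\hat\Lambda$-elliptic functions whose only pole is at $0$, of order at most $L+1$. By Riemann--Roch these take arbitrary values at $L$ distinct nonzero points.
\end{proof}

\begin{ex*}
Let $\bar\sigma$ be the spin opposite to $\sigma$. Expanding \eqref{eq:Im} gives, up to a multiple of $N$,
\[
\begin{aligned}
I_2={}&\frac12\sum_{\sigma,j,k}\Bigl(L\,h'(\lambda_\sigma)_{kj}-U\,h(\lambda_\sigma)_{kj}\,(n_{j\bar\sigma}+n_{k\bar\sigma})\Bigr)c^\dagger_{k\sigma}c_{j\sigma}\\
&+U\sum_{j,k}h(\nu)_{kj}\,\eta_k^+\eta_j^--\frac{U^2}{2}\sum_jn_{j\up}n_{j\dn}.
\end{aligned}
\]
It consists of correlated hopping and pair hopping.
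\end{ex*}

\subsection{Vanishing total twist}

Shifting $\lambda_\dn$ by a period conjugates $H$ and $Q(w)$ by a diagonal gauge transformation. Apart from that, it only adds a multiple of $N_\dn$ to $H$ and multiplies $Q(w)$ by an exponential in $wN_\dn$. So if $\nu\in\Lambda$ we may assume that $\lambda_\dn=-\lambda_\up$.

In this case the chain has Yang's $\eta$-pairing symmetry \cite{Yang}. The operators $\eta^\pm=\sum_j\eta_j^\pm$ generate $\mathfrak{sl}_2$, and $h(-\lambda)=-h(\lambda)^T$ gives $[H,\eta^\pm]=\pm U\eta^\pm$. Let $\mathcal{L}=\ker\eta^-$ be the space of lowest-weight vectors, and let $\Pi$ be the projection onto $\mathcal{L}$ along the image of $\eta^+$. Define $Q^\circ(w)$ by \eqref{eq:Q} and \eqref{eq:frozen}, with the pair kernel $\phi(x,\nu)$ replaced by $\rho(x)$. As before, $w^NQ^\circ(w)=1+wH+O(w^2)$.

\begin{thm}\label{thm:zero}
Let $\lambda_\dn=-\lambda_\up\notin\Lambda$ and $U\neq0$. On $\mathcal{L}$, the operators $\Pi\,Q^\circ(w)$ commute with each other and with $H$.
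\end{thm}

Since $\F=\bigoplus_r(\eta^+)^r\mathcal{L}$, these operators extend uniquely to an $\mathfrak{sl}_2$-invariant commuting family on $\F$, which commutes with $H$.

\begin{proof}
Perturb $\lambda_\dn$ to $-\lambda_\up+\nu$ with $\nu\neq0$ small, and write $H_\nu$ and $Q_\nu(w)$ for the resulting operators. Let $Q^\circ_\nu(w)$ be the variant with pair kernel $\phi(x,\nu)-1/\nu$. It tends to $Q^\circ(w)$ as $\nu\to0$. Since $Q_\nu(d_j)=Q^\circ_\nu(d_j)+(U/\nu)\sum_kd_k$, we have
\begin{equation}\label{eq:poles}
Q_\nu(w)=\sum_{r\geqslant0}\frac{1}{r!}\Bigl(\frac U\nu\Bigr)^r(\eta^+)^r\,Q_\nu^\circ(w)\,(\eta^-)^r .
\end{equation}

Lowest-weight vectors have $N\leqslant L$. Fix such an $N$, and let $\mathcal{L}_n$ be the $n$-electron part of $\mathcal{L}$. The $N$-electron space is the direct sum of the spaces $V_r=(\eta^+)^r\mathcal{L}_{N-2r}$. The maps $(\eta^+)^r\colon\mathcal{L}_{N-2r}\to V_r$ and $(\eta^-)^r\colon V_r\to\mathcal{L}_{N-2r}$ are bijective. By \eqref{eq:poles}, the $(r,r')$ block of $Q_\nu(w)$ is $O(\nu^{-\min(r,r')})$.

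Choose $w_0\neq0$ so small that $\Pi\,Q^\circ(w_0)$ is invertible on $\mathcal{L}$. Let $S_\nu$ act on $V_r$ as $\nu^{r/2}$. Then $S_\nu Q_\nu(w_0)S_\nu$ tends to the block-diagonal operator with the invertible blocks
\[
\frac{U^r}{r!}\,(\eta^+)^r\,\Pi\,Q^\circ(w_0)\,(\eta^-)^r .
\]
Hence $Q_\nu(w_0)^{-1}=S_\nu\bigl(S_\nu Q_\nu(w_0)S_\nu\bigr)^{-1}S_\nu$ has a limit, which is invertible on $V_0$ and zero on the other $V_r$. Let $\Pi_\nu$ be the spectral projection of $Q_\nu(w_0)^{-1}$ for the eigenvalues that stay away from $0$. Then $\Pi_\nu\to\Pi$. By Theorem~\ref{thm:main}, $\Pi_\nu$ commutes with $H_\nu$ and all $Q_\nu(w)$.

For small $\nu$, the projection $\Pi$ maps the image of $\Pi_\nu$ isomorphically onto $V_0$. Its inverse $J_\nu$ tends to the inclusion of $V_0$. The operators $\Pi\,Q_\nu(w)J_\nu$ and $\Pi H_\nu J_\nu$ on $V_0$ are conjugate to restrictions of commuting operators, so they commute. Finally $\Pi\,Q_\nu(w)=\Pi\,Q_\nu^\circ(w)$ by \eqref{eq:poles}, because $\Pi\,\eta^+=0$. Now let $\nu\to0$.
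\end{proof}

\subsection{Application: examples of Hubbard chains}\label{sec:examples}

\subsubsection{Hermitian chains}

Let $\kappa>0$ and $\tau=\I\pi/(\kappa L)$. Wrap the hopping $1/\sinh$ around the ring with a real flux $\vartheta$, as is done for spin chains in \cite{FK,KLe}. Comparing poles and quasiperiods gives
\begin{equation}\label{eq:wrap}
\sum_{m\in\Z}\frac{\kappa\,\E^{-\I\vartheta m}}{\sinh\kappa(x+mL)}=\frac{\E^{\I\vartheta x/L}}{L}\,\phi\Bigl(\frac xL,\frac12+\frac{\vartheta\tau}{2\pi}\Bigr).
\end{equation}
The exponential on the right is a gauge factor. So $-\I H$ is hermitian for $\lambda_\sigma=\frac12+\vartheta_\sigma\tau/(2\pi)$ and imaginary $U$. Theorem~\ref{thm:main} applies if $\vartheta_\up+\vartheta_\dn\notin2\pi\Z$, and Theorem~\ref{thm:zero} covers the remaining interacting chains.

After rescaling, the hopping \eqref{eq:wrap} becomes nearest-neighbour hopping as $\kappa\to\infty$. For the opposite limit take $\vartheta_\sigma>0$ with $\vartheta_\up+\vartheta_\dn<2\pi$. As $\kappa\to0$, all three kernels in \eqref{eq:frozen} tend to $\pi\,\E^{-\I\pi x}/\sin\pi x$. Thus Theorem~\ref{thm:main} persists for the $1/\sin$ chain.

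\subsubsection{Hyperbolic limit}

Put $f(x)=\kappa/\sinh\kappa x$, and let $H_\infty$ be the Hubbard hamiltonian on $\Z$ with hopping $f(k-j)$ and coupling $U$. Define $Q_\infty(w)$ by \eqref{eq:Q} with
\[
\psi_{j\sigma}=\sum_{k\in\Z}f(k-j+w)\,\xi_{k\sigma},\qquad
b_j=U\sum_{k\in\Z}\E^{-\kappa(k-j+w)}f(k-j+w)\,d_k .
\]

\begin{cor}\label{cor:line}
Give the $N$-electron wave functions $\Psi(j_1,\dots,j_N)$ the $\ell^2$-norm of $\E^{\kappa(j_1+\dots+j_N)/2}\,\Psi$. Then $H_\infty$ and the $Q_\infty(w)$, for $w\notin\Z+\I\pi\kappa^{-1}\Z$, are bounded and commute pairwise.
\end{cor}

\begin{proof}
Conjugate by the weight and multiply $Q_\infty(w)$ by $\E^{\kappa wN/2}$. The one-electron kernel becomes $\E^{\kappa x/2}f(x)$ and the pair kernel becomes $f(x)$. Both decay exponentially, which gives boundedness.

With $\tau=\I\pi/(\kappa L)$, the $L$-periodisations of these kernels are $L^{-1}\phi(x/L,\frac14)$ and $L^{-1}\phi(x/L,\frac12)$. Consider the elliptic chain with $\lambda_\up=\lambda_\dn=\frac14$ and coupling $LU$, and label its sites by $(-L/2,L/2]$. Omit the diagonal hopping from $H$, which is a multiple of $N$. As $L\to\infty$, the matrix elements of $H/L$ and $L^{-N}Q(w/L)$ tend to those of the conjugated operators. They decay exponentially in the distance along the ring, uniformly in $L$. By dominated convergence, the commutators in Theorem~\ref{thm:main} pass to the limit.
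\end{proof}

\section{Spectrum}\label{sec:spectrum}

Fix $N_\up$ and $N_\dn$, and let $\nu\notin\Lambda$. By \eqref{eq:Im}, any joint eigenvector of the $Q(w)$ is an eigenvector of $H$. Conversely, every eigenspace of $H$ contains such a vector.

\subsection{Elliptic Lieb--Wu equations}

\begin{prp}\label{prp:roots}
Every joint eigenvalue of the $Q(w)$ has the form
\begin{equation}\label{eq:q}
q(w)=\E^{2\pi\I nw}\prod_{a=1}^NL\,\hat\phi(Lw,z_a),\qquad
\sum_{a=1}^Nz_a\equiv N_\up\lambda_\up+N_\dn\lambda_\dn+n\tau \mod\Z,
\end{equation}
with $n\in\Z$ and $z_a\notin\hat\Lambda$. The corresponding energy is $E=2\pi\I n+L\sum_a\hat\rho(z_a)$.
\end{prp}

\begin{proof}
Let $G$ be the translation $\xi_{j\sigma}\mapsto\xi_{j-1,\sigma}$. From \eqref{eq:frozen},
\[
Q(w+1/L)=Q(w)\,G,\qquad Q(w+\tau)=\E^{-2\pi\I(N_\up\lambda_\up+N_\dn\lambda_\dn)}\,Q(w).
\]
Hence $q$ has constant multipliers for the lattice $L^{-1}\hat\Lambda$, and the first of them is an $L$th root of unity. It is holomorphic off this lattice, and $q(w)=w^{-N}(1+Ew+\cdots)$. So it has $N$ zeros modulo the lattice, which we write as $-z_a/L$. The logarithmic derivative of $q(w)/\prod_aL\hat\phi(Lw,z_a)$ is entire and elliptic, and this quotient equals $1$ at $w=0$. It is therefore $\E^{cw}$ for some $c$. The two multipliers give $c=2\pi\I n$ and the congruence. Expanding at $w=0$ gives $E$.
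\end{proof}

Thus $q$ is determined by the divisor $D=\sum_a[z_a]$ of its \emph{Bethe roots} on the curve $\mathcal{E}=\C/\hat\Lambda$.

\begin{def*}
Let $U\neq0$, and recall $u$ from \eqref{eq:u}. A solution of the \emph{elliptic Lieb--Wu equations} is a triple $(D,A_\up,A_\dn)$ with the following properties.
\begin{itemize}
\item $D$ is an effective divisor of degree $N$ on $\mathcal{E}\setminus\{0\}$, whose sum is $N_\up\lambda_\up+N_\dn\lambda_\dn$ modulo $\Lambda$.
\item $A_\sigma$ is a monic polynomial of degree $N_{\bar\sigma}$.
\item For both $\sigma$, the following function of $z$ vanishes on $D$, counted with multiplicity:
\begin{equation}\label{eq:bethe}
A_\sigma\bigl(u(z)+\partial_\lambda\bigr)\,\theta(\lambda-z)\big|_{\lambda=\lambda_\sigma}.
\end{equation}
\end{itemize}
\end{def*}

The last condition makes sense on $\mathcal{E}$. Indeed, the shift $z\mapsto z+L\tau$ lowers $u$ by $2\pi\I L$ and multiplies $\theta(\lambda-z)$ by a constant times $\E^{2\pi\I L(\lambda-z)}$. So \eqref{eq:bethe} has the same multipliers as $\theta(\lambda_\sigma-z)$.

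\begin{thm}\label{thm:bethe}
Let $U\neq0$ and $\lambda_\up\pm\lambda_\dn\notin\Lambda$. For every joint eigenvalue, the divisor of Bethe roots belongs to a solution of the elliptic Lieb--Wu equations.
\end{thm}

\begin{thm}\label{thm:complete}
Suppose that none of $2\lambda_\up$, $2\lambda_\dn$, $\lambda_\up-\lambda_\dn$ and $\nu,2\nu,\dots,L\nu$ lies in $\Lambda$. Then for all but finitely many $U$ the $Q(w)$ are simultaneously diagonalisable with simple joint spectrum, and Theorem~\ref{thm:bethe} gives a bijection from the joint eigenvalues to the solutions.
\end{thm}

\begin{ex*}
For $N_\dn=0$ we get $\theta(\lambda_\up-z_a)=0$, so the roots are free momenta. For $N_\dn=1$ and roots in general position, the equation with $\sigma=\up$ says that $u(z_a)+\rho(\lambda_\up-z_a)$ is independent of $a$. To recognise the familiar form in general, formally replace $\theta(x)$ by $\sin\pi x$. Then \eqref{eq:bethe} vanishes when $\E^{2\pi\I(z-\lambda_\up)}=A_\up(u+\I\pi)/A_\up(u-\I\pi)$. This is the shape of the first equation of \cite{LW}, with the zeros of $A_\up$ as spin rapidities.
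\end{ex*}

\subsection{Proof of Theorem~\ref{thm:bethe}}

The proof rests on an inversion relation. For $S\subseteq\{1,\dots,L\}$, let $\det_S$ denote the principal minor on $S$.

\begin{prp}\label{prp:inv}
Under the assumptions of Theorem~\ref{thm:bethe} there are operators $\widetilde Q(w)$, holomorphic off $L^{-1}\hat\Lambda$, and operators $O_S$, independent of $w$, such that
\begin{equation}\label{eq:inv}
\widetilde Q(w)\,Q(w)=\det C(w,\lambda_\up)\sum_SU^{|S|}\,{\det}_S\bigl(u(-Lw)+h(\lambda_\up+Lw)\bigr)\,O_S .
\end{equation}
On states with $N_\dn$ down spins, $O_S=0$ for $|S|>N_\dn$, and $\sum_{|S|=N_\dn}O_S$ is the identity.
\end{prp}

\begin{proof}
Put $s_{kj}=(k-j)/L+w$ and $\psi_j=\psi_{j\up}$. Introduce further odd variables $\alpha_j,\beta_j,\gamma_j$ and a second copy $\xi'_{j\sigma}$ of the generators of $\F$. Normalise the Berezin integral by $\int\mathrm{d}\xi_\up\,\mathrm{d}\gamma\,\prod_j\xi_{j\up}\gamma_j=1$. For $f(\xi_\up,\xi_\dn)\in\F$ define
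\[
\bigl(\widetilde Q(w)f\bigr)(\xi')=\int\mathrm{d}\xi_\up\,\mathrm{d}\gamma\;\exp\Bigl(\sum_j\gamma_j(\xi'_{j\up}-\psi_j)\Bigr)f(\xi_\up,\omega),
\]
where
\[
\omega_k=\sum_l\Bigl(\phi(-s_{kl},\lambda_\dn)-U\,\phi(-s_{kl},\lambda_\dn-\lambda_\up)\,\gamma_l\,\xi_{k\up}\Bigr)\xi'_{l\dn}.
\]
This operator is holomorphic off $L^{-1}\hat\Lambda$. By continuity it suffices to prove \eqref{eq:inv} when $C(w,\lambda_\up)$ is invertible.

\emph{Step 1: a generating function.}
The coefficients of $\Omega=\exp\sum_j(\alpha_j\xi_{j\up}+\beta_j\xi_{j\dn})$ form a basis of $\F$. By \eqref{eq:Q},
\[
Q(w)\,\Omega=\exp\Bigl(\sum_j\alpha_j\psi_j+\sum_{j,k}\beta_j\bigl(\phi(s_{kj},\lambda_\dn)+U\phi(s_{kj},\nu)\,\alpha_j\xi_{k\up}\bigr)\xi_{k\dn}\Bigr).
\]
Write $\chi_j=\alpha_j-\gamma_j$. Then
\begin{equation}\label{eq:berezin}
\widetilde Q(w)\,Q(w)\,\Omega=\int\mathrm{d}\xi_\up\,\mathrm{d}\gamma\;\exp\Bigl(\sum_j\gamma_j\xi'_{j\up}+\sum_j\chi_j\psi_j+\sum_{j,l}\beta_jM_{jl}\,\xi'_{l\dn}\Bigr).
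\end{equation}
Since $\xi_{k\up}^2=0$, the matrix $M$ has no term of order $U^2$:
\[
\begin{aligned}
M_{jl}={}&\bigl(C(-w,\lambda_\dn)\,C(w,\lambda_\dn)\bigr)_{lj}\\
&+U\sum_k\Bigl(\phi(s_{kj},\nu)\,\phi(-s_{kl},\lambda_\dn)\,\alpha_j-\phi(s_{kj},\lambda_\dn)\,\phi(-s_{kl},\lambda_\dn-\lambda_\up)\,\gamma_l\Bigr)\xi_{k\up}.
\end{aligned}
\]

\emph{Step 2: the dependence on $w$.}
Both products in the second line have the form $-\phi(s_{kj},\lambda_\up+\lambda')\,\phi(s_{kl},-\lambda')$, with $\lambda'=\lambda_\dn$ or $\lambda'=\lambda_\dn-\lambda_\up$. For $j\neq l$, \eqref{eq:fay} writes this as a combination of $\phi(s_{kj},\lambda_\up)$ and $\phi(s_{kl},\lambda_\up)$, with coefficients independent of $k$ and $w$. For $j=l$, by \eqref{eq:fay2} it is $\phi'(s_{kj},\lambda_\up)$ plus a constant multiple of $\phi(s_{kj},\lambda_\up)$. Using Lemma~\ref{lem:fourier} for the first line and for $\partial_w\psi_j$, we obtain
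\[
M_{jl}=\delta_{jl}\Bigl(X+U\chi_j\sum_mK_{mj}\psi_m\Bigr)+R_{jl},\qquad
\begin{aligned}X&=L^2\hat\rho'(Lw),\\ K&=h(\lambda_\up+Lw)-L\hat\rho(Lw).\end{aligned}
\]
Here $R_{jl}$ is a combination of $1$, $\alpha_j\psi_j$, $\alpha_j\psi_l$, $\gamma_l\psi_j$ and $\gamma_l\psi_l$, with coefficients independent of $w$. Now take the $\psi_j$ as integration variables in place of the $\xi_{k\up}$. This produces the factor $\det C(w,\lambda_\up)$, and the remaining integral depends on $w$ only through $X$ and $K$.

\emph{Step 3: only principal minors survive.}
Expand the exponential of the $\delta_{jl}$-terms as a sum over subsets $S$. The summand for $S$ carries the factor $\prod_{j\in S}\beta_j\xi'_{j\dn}$, which kills every $\beta_jR_{jl}\xi'_{l\dn}$ with $j\in S$ or $l\in S$. Hence the variables $\psi_j$ with $j\in S$ occur only in
\[
\prod_{j\in S}\E^{\chi_j\psi_j}\Bigl(X+U\chi_j\sum_mK_{mj}\psi_m\Bigr)=\prod_{j\in S}\Bigl(X+\chi_j\sum_m(X+UK)_{mj}\,\psi_m\Bigr).
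\]
The integral selects the part that contains all these $|S|$ variables. There are $|S|$ factors, each of degree at most one in $\psi$, so this part is $\det_S(X+UK)\prod_{j\in S}\chi_j\psi_j$. As $\hat\rho$ is odd, $X+UK=U\bigl(u(-Lw)+h(\lambda_\up+Lw)\bigr)$. This proves \eqref{eq:inv}, with
\[
O_S\,\Omega=\int\mathrm{d}\psi\,\mathrm{d}\gamma\,\prod_{j\in S}\bigl(\beta_j\xi'_{j\dn}\,\chi_j\psi_j\bigr)\exp\Bigl(\sum_j\gamma_j\xi'_{j\up}+\sum_{j\notin S}\chi_j\psi_j+\sum_{j,l\notin S}\beta_jR_{jl}\,\xi'_{l\dn}\Bigr).
\]

The degree in $\beta$ counts down spins, and here it is at least $|S|$. In degree exactly $|S|$ no $R_{jl}$ contributes. The integral over $\psi$ then sets $\gamma=\alpha$, leaving $\exp\bigl(\sum_j\alpha_j\xi'_{j\up}\bigr)\prod_{j\in S}\beta_j\xi'_{j\dn}$. So for $|S|=N_\dn$ the operator $O_S$ projects onto the states whose down spins occupy $S$. These projections sum to the identity.
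\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bethe}]
Let $Q(w)\Psi=q(w)\Psi$, and choose a linear form $\ell$ with $\ell(\Psi)=1$. By \eqref{eq:frob} we have $\det C(w,\lambda_\up)=g(w)\,\theta(\lambda_\up+Lw)$, where $g$ is holomorphic and nonzero off $L^{-1}\hat\Lambda$. With the polynomials $P_S$ of Lemma~\ref{lem:DP}, put
\[
A_\up=\sum_SU^{|S|-N_\dn}\,\ell(O_S\Psi)\,P_S .
\]
By Proposition~\ref{prp:inv} this is monic of degree $N_\dn$, and for $z=-Lw$ we have
\[
q(w)\;\ell\bigl(\widetilde Q(w)\Psi\bigr)=U^{N_\dn}g(w)\;A_\up\bigl(u(z)+\partial_\lambda\bigr)\,\theta(\lambda-z)\big|_{\lambda=\lambda_\up}.
\]
The left-hand side vanishes on $D$, with multiplicity. Exchanging the two spins gives $A_\dn$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:complete}}

Let $d=\binom{L}{N_\up}\binom{L}{N_\dn}$ be the dimension of the sector. We find $d$ distinct eigenvalues, and show that there are at most $d$ solutions. Let $Z_\sigma=\sum_{n\bmod L}[\lambda_\sigma+n\tau]$ be the divisor of $\theta(\lambda_\sigma-z)$ on $\mathcal{E}$.

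\emph{Step 1: distinct eigenvalues.}
At $U=0$, Lemma~\ref{lem:fourier} shows that the divisors of Bethe roots are the $D_\up+D_\dn$ with $0\leqslant D_\sigma\leqslant Z_\sigma$ of degree $N_\sigma$. They are distinct, since $Z_\up$ and $Z_\dn$ are disjoint. So for a suitable $w_0$ the discriminant of $Q(w_0)$ is a nonzero polynomial in $U$. For all but finitely many $U$ there are thus $d$ distinct joint eigenvalues. By Theorem~\ref{thm:bethe} they give $d$ distinct solutions.

\emph{Step 2: compactification.}
Put $v_U=Uu=L^2\hat\rho'+UL\hat\rho$. After rescaling the argument of $A_\sigma$, replace \eqref{eq:bethe} by the entire function
\[
F_\sigma(z)=\hat\theta(z)^{2N_{\bar\sigma}}\,A_\sigma\bigl(v_U(z)+U\partial_\lambda\bigr)\,\theta(\lambda-z)\big|_{\lambda=\lambda_\sigma}.
\]
It is a section of a fixed line bundle on $\mathcal{E}$, and depends polynomially on $U$. Now allow $A_\sigma$ to be any nonzero polynomial of degree at most $N_{\bar\sigma}$, up to scale, and allow $D$ to contain $0$. The condition on the sum of $D$ and the vanishing of $F_\up,F_\dn$ on $D$ define a closed algebraic set
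\[
\mathcal{X}\subset\mathrm{Sym}^N\mathcal{E}\times\PP^{N_\dn}\times\PP^{N_\up}\times\C .
\]
It is proper over the $U$-line. For $U\neq0$ its fibre $\mathcal{X}_U$ contains all solutions.

\emph{Step 3: the fibre at $U=0$.}
The map $v_0\colon\mathcal{E}\to\PP^1$ is the quotient by $z\mapsto-z$. By our assumptions, the $2L$ points of $Z_\up+Z_\dn$ are unramified and have distinct images. Let $a_\sigma$ be the divisor of degree $N_{\bar\sigma}$ on $\PP^1$ defined by $A_\sigma$, with any missing roots placed at infinity. The vanishing conditions read
\[
D\leqslant v_0^*a_\sigma+Z_\sigma,\qquad\sigma=\up,\dn .
\]
Fix $s\in\PP^1$. Let $m_\sigma$ be its multiplicity in $a_\sigma$, and let $D_s$ be the part of $D$ above $s$.
\begin{itemize}
\item If no point of $Z_\up+Z_\dn$ lies above $s$, then $D_s\leqslant\min(m_\up,m_\dn)\,v_0^*[s]$.
\item If $z\in Z_\up$ lies above $s$, then $D_s\leqslant\min(m_\up+1,m_\dn)\,[z]+\min(m_\up,m_\dn)\,[-z]$. The case of $Z_\dn$ is symmetric.
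\end{itemize}
In every case $\deg D_s\leqslant m_\up+m_\dn$. Both sides sum to $N$ over all $s$, so equality holds everywhere. In the first case this forces $m_\up=m_\dn$ and $D_s=m_\up v_0^*[s]$. In the second it forces $m_\dn-m_\up\in\{0,1\}$ and $D_s=m_\up v_0^*[s]+(m_\dn-m_\up)[z]$. With $a=\min(a_\up,a_\dn)$ and $r=\deg a$, it follows that
\[
D=v_0^*a+D_\up+D_\dn,\qquad a_{\bar\sigma}=a+v_0(D_\sigma),\qquad 0\leqslant D_\sigma\leqslant Z_\sigma,\qquad\deg D_\sigma=N_\sigma-r .
\]
The sum of this divisor is $N_\up\lambda_\up+N_\dn\lambda_\dn-r\nu$ modulo $\Lambda$. Hence $r\nu\in\Lambda$, and since $r\leqslant L$ we get $r=0$. So $\mathcal{X}_0$ consists of exactly the $d$ free solutions.

\emph{Step 4: deformation.}
At a free solution the $z_a$ are distinct, and the $N$ roots of $A_\up A_\dn$ are finite and distinct. Use these $2N$ numbers as local coordinates. Let $z_a$ be near a point of $D_\sigma$. At $U=0$, up to nonvanishing factors, the equation $F_\sigma(z_a)=0$ is $\theta(\lambda_\sigma-z_a)=0$. Likewise $F_{\bar\sigma}(z_a)=0$ says that the corresponding root of $A_{\bar\sigma}$ equals $v_0(z_a)$. The jacobian of these $2N$ equations is triangular and invertible.

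By the implicit function theorem and properness, $\mathcal{X}_U$ has at most $d$ points for small $|U|$. The set of $U$ for which it has more than $d$ points is constructible, by Chevalley's theorem. It misses a disc, so it is finite. Together with Step~1 this proves the theorem. \qed

\subsection{Equal twists}

When $\lambda_\up=\lambda_\dn$ the chain is invariant under spin rotations, and the two equations \eqref{eq:bethe} merge as follows.

\begin{cor}\label{cor:equal}
Let $U\neq0$ and $\lambda_\up=\lambda_\dn=\lambda$ with $2\lambda\notin\Lambda$. For every joint eigenvalue there are monic polynomials $A,B$ with $\deg A<\deg B$ and $\deg A+\deg B\leqslant N+1$, such that
\[
A\bigl(u(z)+\partial_\lambda\bigr)\,\theta(\lambda-z)\qquad\text{and}\qquad B\bigl(u(z)+\partial_\lambda\bigr)\,\theta(\lambda-z)
\]
vanish on the divisor $D$ of Bethe roots.
\end{cor}

\begin{proof}
Take $\lambda_\dn=\lambda+\epsilon$, and triangularise the commuting $Q(w)$ by a unitary matrix. Along some sequence $\epsilon\to0$ these unitary matrices converge. So the given eigenvalue is a limit of joint eigenvalues, and by Hurwitz's theorem $D$ is the limit of their divisors $D_\epsilon$.

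Let $W_\epsilon$ be the plane of functions of $s$ spanned by $A_\up(s)$ and $\E^{\epsilon s}A_\dn(s)$. By Theorem~\ref{thm:bethe}, $f(\partial_\lambda)\bigl(\E^{\lambda u(z)}\theta(\lambda-z)\bigr)$ vanishes on $D_\epsilon$ for all $f\in W_\epsilon$. This plane lies in the span of the successive divided differences of $x\mapsto\E^{xs}$, at the node $0$ taken $N_\dn+1$ times followed by $\epsilon$ taken $N_\up+1$ times. These tend to $s^m/m!$ for $0\leqslant m\leqslant N+1$, and the corresponding operators tend to $\partial_\lambda^m/m!$.

Along a subsequence, $W_\epsilon$ therefore tends to a plane of polynomials that has the same vanishing property on $D$. The wronskian of $W_\epsilon$ is $\E^{\epsilon s}$ times a polynomial of degree at most $N$. So the wronskian of the limit has degree at most $N$. For a monic basis $A,B$ with $\deg A<\deg B$, this degree is $\deg A+\deg B-1$.
\end{proof}

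\section{Discussion}\label{sec:discussion}

We have shown that the elliptic Hubbard chain is integrable. In \S\ref{sec:classical}--\ref{sec:hybrid} we built a hybrid system whose zero-curvature equation (Theorem~\ref{thm:hybrid}) follows from Fay's identity and the classical equations of motion. Freezing it gave the commuting transfer matrix (Theorem~\ref{thm:main}), with variants for vanishing total twist (Theorem~\ref{thm:zero}) and for the infinite line (Corollary~\ref{cor:line}). In \S\ref{sec:spectrum} an inversion relation led to the elliptic Lieb--Wu equations, which for generic parameters describe the spectrum exactly (Theorems~\ref{thm:bethe} and~\ref{thm:complete}).

Some questions remain. We have not given formulas for the eigenvectors. For equal twists, we have not determined which solutions in Corollary~\ref{cor:equal} are physical. On the infinite line the pair kernel decays in one direction only, which is why Corollary~\ref{cor:line} needs a weight. It would be useful to extract from $Q_\infty(w)$ charges with exponentially decaying densities, and to compare them with the currents of \cite{IS,Sha}.

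Finally, the hybrid systems in \cite{KL,LRS} are partial classical limits of fully quantum many-body systems, whereas ours was constructed directly. A quantisation of \eqref{eq:eom} compatible with \eqref{eq:zc} would give a Hubbard model whose sites are themselves quantum particles.

\appendix
\section{Elliptic preliminaries}\label{app}

\subsection{Elliptic functions}

The theta function obeys $\theta(x+1)=-\theta(x)$ and $\theta(x+\tau)=-\E^{-\I\pi\tau-2\pi\I x}\theta(x)$. Hence $\rho$ and $\phi$ have period $1$, while
\[
\rho(x+\tau)=\rho(x)-2\pi\I,\qquad\phi(x+\tau,\lambda)=\E^{-2\pi\I\lambda}\phi(x,\lambda).
\]
Moreover $\phi(x,\lambda)=\phi(\lambda,x)=-\phi(-x,-\lambda)=1/x+\rho(\lambda)+O(x)$. A prime on $\phi$ refers to its first argument, so $\phi'(x,\lambda)=\phi(x,\lambda)\bigl(\rho(x+\lambda)-\rho(x)\bigr)$.

We use the genus-one Fay identity and its degenerations, see \cite{Fay} or \cite[Appendix~A]{ZZ}:
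\begin{align}
\phi(a,\lambda)\,\phi(b,\lambda')&=\phi(a-b,\lambda)\,\phi(b,\lambda+\lambda')+\phi(b-a,\lambda')\,\phi(a,\lambda+\lambda'),\label{eq:fay}\\
\phi(a,\lambda)\,\phi(a,\lambda')&=\bigl(\rho(\lambda)+\rho(\lambda')\bigr)\,\phi(a,\lambda+\lambda')-\phi'(a,\lambda+\lambda'),\label{eq:fay2}\\
\phi(a,\lambda)\,\phi(b,\lambda)&=\phi(a+b,\lambda)\,\bigl(\rho(a)+\rho(b)+\rho(\lambda)-\rho(a+b+\lambda)\bigr),\label{eq:fay3}\\
\phi(a,\lambda)\,\phi(-a,\lambda)&=\rho'(a)-\rho'(\lambda).\label{eq:fay4}
\end{align}
We also need the Frobenius determinant formula, see again \cite{Fay}:
\begin{equation}\label{eq:frob}
\det\bigl(\phi(a_k-b_j,\lambda)\bigr)_{k,j}=\frac{\theta\bigl(\lambda+\sum_k(a_k-b_k)\bigr)}{\theta(\lambda)}\;\frac{\prod_{j<k}\theta(a_j-a_k)\,\theta(b_k-b_j)}{\prod_{j,k}\theta(a_k-b_j)} .
\end{equation}

\subsection{Hopping matrices}

\begin{lem}\label{lem:fourier}
Let $\lambda\notin\Lambda$. On the vector $(\E^{2\pi\I jn/L})_j$, the matrices $C(w,\lambda)$ and $h(\lambda)$ have the eigenvalues
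\[
\E^{2\pi\I nw}\,L\,\hat\phi(Lw,\lambda+n\tau)\qquad\text{and}\qquad\varepsilon_n(\lambda)=2\pi\I n+L\,\hat\rho(\lambda+n\tau).
\]
Consequently $C(-w,\lambda)\,C(w,\lambda)-L^2\hat\rho'(Lw)$ is independent of $w$, and
\[
C(w,\lambda)^{-1}\,\partial_wC(w,\lambda)=h(\lambda+Lw)-L\,\hat\rho(Lw).
\]
\end{lem}

\begin{proof}
The matrix $C$ is circulant, with eigenvalue $\sum_{m\bmod L}\E^{-2\pi\I mn/L}\phi(w+m/L,\lambda)$. This sum and the claimed expression have the same poles and residues. They also have the same multipliers, namely $\E^{2\pi\I n/L}$ under $w\mapsto w+1/L$ and $\E^{-2\pi\I\lambda}$ under $w\mapsto w+\tau$. A nonzero entire function with these multipliers would be a multiple of an exponential, which forces $\lambda\in\Lambda$. So the two agree. Expanding at $w=0$ gives $\varepsilon_n$. The last two claims follow from \eqref{eq:fay4} and by taking logarithmic derivatives.
\end{proof}

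The next lemma is a case of the form of the Calogero--Moser spectral curve found by D'Hoker and Phong \cite{DP}. We include a proof.

\begin{lem}\label{lem:DP}
For each $S\subseteq\{1,\dots,L\}$ there is a monic polynomial $P_S$ of degree $|S|$ such that, for all $u$ and $\lambda$,
\[
\theta(\lambda)\,{\det}_S\bigl(u+h(\lambda)\bigr)=P_S(u+\partial_\lambda)\,\theta(\lambda).
\]
\end{lem}

\begin{proof}
Take $a_k=k/L+\epsilon_k$ and $b_j=j/L$, for $j,k\in S$, in \eqref{eq:frob}. This gives
\[
\theta(\lambda)\,{\det}_S\Bigl(\E^{u\epsilon_k}\phi\Bigl(\frac{k-j}{L}+\epsilon_k,\lambda\Bigr)\Bigr)_{k,j}=\frac{g(\epsilon)}{\prod_{k\in S}\epsilon_k}\;\E^{(u+\partial_\lambda)\sum_k\epsilon_k}\,\theta(\lambda),
\]
where $g$ is holomorphic near $0$, independent of $u$ and $\lambda$, and $g(0)=1$. Take the constant term in each $\epsilon_k$. On the left, row $k$ depends only on $\epsilon_k$, so we get the required minor. On the right we get a monic polynomial of degree $|S|$ in $u+\partial_\lambda$, applied to $\theta(\lambda)$.
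\end{proof}

\begin{thebibliography}{LRS24}

\bibitem[BG95]{BG} P.-A. Bares and F. Gebhard, J. Low Temp. Phys. \textbf{99} (1995), 565.

\bibitem[Cha24]{Cha} O. Chalykh, \emph{Integrability of the Inozemtsev spin chain}, arXiv:2407.03276.

\bibitem[DP98]{DP} E. D'Hoker and D. H. Phong, \emph{Calogero--Moser systems in $SU(N)$ Seiberg--Witten theory}, Nucl. Phys. B \textbf{513} (1998), 405.

\bibitem[Fay73]{Fay} J. D. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[FK96]{FK} T. Fukui and N. Kawakami, Phys. Rev. Lett. \textbf{76} (1996), 4242.

\bibitem[GI96]{GI} F. G\"ohmann and V. I. Inozemtsev, \emph{The Yangian symmetry of the Hubbard models with variable range hopping}, Phys. Lett. A \textbf{214} (1996), 161; arXiv:cond-mat/9512071.

\bibitem[GR92]{GR} F. Gebhard and A. E. Ruckenstein, \emph{Exact results for a Hubbard chain with long-range hopping}, Phys. Rev. Lett. \textbf{68} (1992), 244.

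\bibitem[Ino90]{Ino90} V. I. Inozemtsev, \emph{On the connection between the one-dimensional $S=1/2$ Heisenberg chain and Haldane--Shastry model}, J. Stat. Phys. \textbf{59} (1990), 1143.

\bibitem[Ino02]{Ino02} V. I. Inozemtsev, \emph{Integrable Heisenberg--van Vleck chains with variable range exchange}, arXiv:hep-th/0201001.

\bibitem[IS01]{IS} V. I. Inozemtsev and R. Sasaki, \emph{Scalar symmetries of the Hubbard models with variable range hopping}, arXiv:hep-th/0106130.

\bibitem[KL25]{KL} R. Klabbers and J. Lamers, \emph{Modular families of elliptic long-range spin chains from freezing}, arXiv preprint, July 2025.

\bibitem[KLe26]{KLe} R. Klabbers and A. Lefebvre, \emph{Fukui--Kawakami chains: spectrum and hidden $\mathfrak{gl}(1|1)$-symmetry}, arXiv:2609.04378.

\bibitem[Kri80]{Kri} I. M. Krichever, \emph{Elliptic solutions of the Kadomtsev--Petviashvili equation and integrable systems of particles}, Funct. Anal. Appl. \textbf{14} (1980), 282.

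\bibitem[LRS24]{LRS} A. Liashyk, N. Reshetikhin and I. Sechin, \emph{Quantum integrable systems on a classical integrable background}, arXiv preprint, 2024.

\bibitem[LW68]{LW} E. H. Lieb and F. Y. Wu, \emph{Absence of Mott transition in an exact solution of the short-range, one-band model in one dimension}, Phys. Rev. Lett. \textbf{20} (1968), 1445.

\bibitem[Mur98]{Mur} S. Murakami, \emph{New integrable extension of the Hubbard chain with variable range hopping}, arXiv:cond-mat/9802066.

\bibitem[MV24]{MV} A. V. Mikhailov and P. Vanhaecke, \emph{Commutative Poisson algebras from deformations of noncommutative algebras}, Lett. Math. Phys. \textbf{114} (2024).

\bibitem[NP94]{NP} F. W. Nijhoff and G.-D. Pang, \emph{A time-discretized version of the Calogero--Moser model}, Phys. Lett. A \textbf{191} (1994), 101.

\bibitem[PG92]{PG} V. Pasquier and M. Gaudin, \emph{The periodic Toda chain and a matrix generalization of the Bessel function recursion relations}, J. Phys. A \textbf{25} (1992), 5243.

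\bibitem[Pol93]{Pol} A. P. Polychronakos, \emph{Lattice integrable systems of Haldane--Shastry type}, Phys. Rev. Lett. \textbf{70} (1993), 2329.

\bibitem[Sha86]{Sha} B. S. Shastry, \emph{Exact integrability of the one-dimensional Hubbard model}, Phys. Rev. Lett. \textbf{56} (1986), 2453.

\bibitem[Yan89]{Yang} C. N. Yang, \emph{$\eta$ pairing and off-diagonal long-range order in a Hubbard model}, Phys. Rev. Lett. \textbf{63} (1989), 2144.

\bibitem[ZZ21]{ZZ} A. Zabrodin and A. Zotov, \emph{Field analogue of the Ruijsenaars--Schneider model}, arXiv:2107.01697.

\end{thebibliography}

\end{document}
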